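\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\ab}[2]{\langle#1,#2\rangle}
\newcommand{\jp}[1]{\llbracket#1\rrbracket}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}

\title{Convergent nonconforming approximation of the Navier--Stokes--Fourier system with anisotropic viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
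We prove that an implicit Crouzeix--Raviart/finite volume method for the Navier--Stokes--Fourier system in $\mathbb R^3$ converges, along a subsequence, to a weak solution. The data may be large, and no bound on the numerical solutions is assumed. The fluid is the monatomic gas with radiation of Feireisl and Novotn\'y, with temperature dependent transport coefficients. Its viscosity may contain an anisotropic part of arbitrary amplitude. Corrected fluxes of Marini type turn the method into exact balance laws, from which we deduce strong convergence of the temperature and the density. A consequence is the global existence of weak solutions for heat conducting compressible fluids with anisotropic viscosity.
\end{abstract}

\noindent\textbf{Keywords} Navier--Stokes--Fourier system, anisotropic viscosity, weak solutions, Crouzeix--Raviart element, Raviart--Thomas element

\noindent\textbf{Mathematics Subject Classification} 65M12, 65M60, 35Q30, 76N10

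\section{Introduction and preliminaries}\label{sec1}

Global weak solutions for compressible viscous fluids were constructed by Lions \cite{Lions} in the barotropic case, see also \cite{F01}. Feireisl and Novotn\'y \cite{FN} extended the theory to the full Navier--Stokes--Fourier (NSF) system. The central step is strong convergence of approximate densities. It rests on an identity for the effective viscous flux, obtained by testing the momentum equation with a nonlocal function of the density.

This step is hard to reproduce for a numerical method. Karper \cite{Karper} did so for a Crouzeix--Raviart (CR) method with the pressure $\rho^\gamma$, $\gamma>3$. Smaller exponents are treated in \cite{FL} through measure-valued solutions, and in \cite{PS} for steady flow. For the NSF system, Feireisl, Karper and Novotn\'y \cite{FKN} proved convergence with constant viscosities and a pressure containing a term $\rho^\gamma$, again with $\gamma>3$. The pressure in \cite{FN} grows only like $\rho^{5/3}$. Convergence of finite volume methods is proved in \cite{FLMS}, and recently to weak solutions in \cite{FLSY}. To our knowledge, that line of work presupposes uniform bounds on the numerical solutions.

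Anisotropic viscosity, such as the eddy viscosity of geophysical models, causes a second difficulty. The effective viscous flux becomes nonlocal and loses its sign, so that even existence is in question. Bresch and Jabin \cite{BJ} obtained barotropic weak solutions for small anisotropy and large $\gamma$. Bresch and Burtea \cite{BB} removed the smallness for the quasi-stationary Stokes system. They point out that their argument needs a pure power law pressure and does not seem to extend to flows with inertia.

In this paper we address both problems for the equation of state of \cite{FN}. Theorem \ref{main} shows that the method \eqref{scheme} converges to a weak solution on shape regular, quasi-uniform tetrahedral meshes, without angle conditions. The anisotropic part of the viscosity is restricted only in its growth at high temperature. We know of no earlier unconditional convergence theorem for this equation of state, even with isotropic viscosity. Nor do we know of a large data existence theorem for the NSF system with large anisotropy.

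Our starting point comes from the superconvergence analysis of Li \cite{Li}. There, all lower order terms of a nonconforming method are treated as a piecewise constant load. Marini's identity \cite{Marini} for the Poisson equation then produces a Raviart--Thomas (RT) flux close to the numerical one, and the analysis is done on this conforming flux. We treat inertia, convection and entropy production as such loads. The numerical solution then satisfies balance laws exactly in the sense of distributions, and these can be tested with truncated nonlocal potentials without interpolation.

We now fix the setting. Let $\Omega\subset\mathbb R^3$ be a bounded connected Lipschitz polyhedron and $Q=(0,T)\times\Omega$. The NSF system reads
\begin{subequations}\label{NSF}
\begin{align}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p&=\dv(\A\nabla u),\label{NSFb}\\
\partial_tS+\dv(Su-\K\nabla\log\theta)&=\theta^{-1}\A\nabla u:\nabla u+\K\nabla\log\theta\cdot\nabla\log\theta,\label{NSFc}
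\end{align}
\end{subequations}
with $u=0$ and $\K\nabla\theta\cdot n=0$ on $\partial\Omega$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the discretization, and $A\approx B$ if also $B\lesssim A$. Let $\xi^{\rm s}$ be the symmetric part of a matrix $\xi$, and $\xi^0$ the trace-free part of $\xi^{\rm s}$. We assume
\begin{equation}\label{visc}
\begin{gathered}
\A(\theta)\xi=2\mu(\theta)\xi^0+\lambda(\theta)(\tr\xi)I+\mathbb B(\theta)\xi^{\rm s},\qquad \K(\theta)y\cdot y\approx(1+\theta^3)|y|^2,\\
\mu\approx1+\theta,\qquad0\le\lambda\lesssim1+\theta,\qquad|\mathbb B|\lesssim(1+\theta)^{1/2}.
\end{gathered}
\end{equation}
The coefficients are continuous in $\theta\geq0$, the matrix $\K$ is symmetric, and $\mathbb B$ is a symmetric positive semidefinite map on symmetric matrices. No constant in \eqref{visc} has to be small.

With $\gamma=5/3$, $Z=\rho\theta^{-3/2}$ and $a>0$, the pressure, internal energy and entropy per unit volume are
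\[
p=\theta^{5/2}P(Z)+\tfrac a3\theta^4,\quad E=\tfrac32\theta^{5/2}P(Z)+a\theta^4,\quad S=\rho\Psi(Z)+\tfrac{4a}3\theta^3,
\]
where $\Psi'=-\frac32(\gamma P-ZP')/Z^2$. As in \cite{FN}, $P\in C^1[0,\infty)$ satisfies
\[
P(0)=0,\quad P'>0,\quad0<\gamma P-ZP'\lesssim Z\ \ (Z>0),\quad\lim_{Z\to\infty}P/Z^\gamma=p_\infty>0.
\]
Integrating $(P/Z^\gamma)'$ gives $0\le P-p_\infty Z^\gamma\lesssim Z$, and so $|P'-\gamma p_\infty Z^{2/3}|\lesssim1$. Also $0<-\Psi'\lesssim1/Z$. Therefore
\begin{gather}
p\approx E\approx\rho^\gamma+\rho\theta+\theta^4,\quad\partial_\rho p\approx\theta+\rho^{2/3},\quad|\partial_\rho(p-p_\infty\rho^\gamma)|\lesssim\theta,\label{eosp}\\
\partial_\theta S\ge4a\theta^2,\qquad|S|\lesssim\theta^3+\rho(1+|\log\rho|+|\log\theta|),\label{eosS}\\
S\le\rho\Psi(Z_0)+C(Z_0)(\theta^{3/2}+\theta^3)\quad\text{for each }Z_0>0.\label{eosup}
\end{gather}
The free energy $\Lambda=E-\theta S$ obeys the Gibbs relations
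\begin{equation}\label{Gibbs}
\rho\partial_\rho\Lambda-\Lambda=p,\qquad\partial_\rho^2\Lambda=\partial_\rho p/\rho,\qquad\partial_\theta E=\theta\partial_\theta S.
\end{equation}
Put $m=\rho u$ and $H=\frac12\rho|u|^2+E$. The initial data satisfy $\rho_0\ge0$, $\int_\Omega\rho_0>0$, $\theta_0>0$, and $H_0,\ \rho_0\log\theta_0\in L^1(\Omega)$. We abbreviate $L^r(0,T;X(\Omega))$ to $L^rX$. The symbols $\ab\cdot\cdot$ and $\|\cdot\|$ refer to $L^2(\Omega)$.

\begin{definition}\label{weak}
A weak solution consists of $\rho\ge0$ in $L^\infty L^\gamma$, $u\in L^2H_0^1$, and $\theta>0$ in $L^\infty L^4$ with $\log\theta,\theta^{3/2}\in L^2H^1$, such that the following hold with the given initial data.
\begin{enumerate}
\item For $B(z)=z$ and every $B\in C^1[0,\infty)$ that is constant for large $z$,
\[
\partial_tB(\rho)+\dv(B(\rho)u)+(\rho B'(\rho)-B(\rho))\dv u=0
\]
against test functions in $C_c^\infty([0,T)\times\overline\Omega)$.
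\item Equation \eqref{NSFb} holds against $C_c^\infty([0,T)\times\Omega)^3$.
\item Relation \eqref{NSFc} holds with $\ge$ against nonnegative test functions in $C_c^\infty([0,T)\times\overline\Omega)$.
\item $\int_\Omega H(t)=\int_\Omega H_0$ for almost every $t$.
\end{enumerate}
\end{definition}

Let $\mathcal T_h$ be shape regular, quasi-uniform, conforming tetrahedral meshes of size $h\to0$. The time step $\tau$ divides $T$, and $h\lesssim\tau\to0$. The CR space $\cV_h$ \cite{CR} consists of piecewise affine $v$ whose mean $v_F$ over each face $F$ is single-valued. In $\cV_{0,h}$ these means vanish on $\partial\Omega$. The space $\mathcal{RT}_h$ consists of $H(\dv)$ fields of the form $c+c'x$, with $c'$ scalar, on each element. We write $\nabla_h$ and $\dv_h$ for piecewise derivatives, $\hat v$ for the elementwise mean, and $x_K,x_F$ for centroids. On a face $F=K\cap L$ of $K$ we set $\jp v=v|_K-v|_L$, and $\jp v=v|_K$ on $\partial\Omega$.

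For piecewise affine $v$, let $v^c$ be the continuous piecewise affine function obtained by averaging at vertices. For velocities we set $v^c=0$ on $\partial\Omega$. It is known \cite{KP} that
\begin{equation}\label{avg}
\|v-v^c\|^2+h^2\|\nabla_h(v-v^c)\|^2\lesssim h\sum_F\|\jp v\|_{L^2(F)}^2,
\end{equation}
where boundary faces are included only for velocities. Jumps of $v\in\cV_h$ have mean zero. Hence inverse estimates and integration by parts give, for $2\le r\le6$ and $\Xi\in H_0^1$,
\begin{gather}
\|v-v^c\|_{L^r}+\|v-\hat v\|_{L^r}+h\|\nabla_hv\|_{L^r}\lesssim h^{3/r-1/2}\|\nabla_hv\|,\label{inv}\\
|\ab{\nabla_hv-\nabla v^c}\Xi|\lesssim h\|\nabla_hv\|\|\nabla\Xi\|.\label{nc}
\end{gather}
Since $\|\nabla v^c\|^2\le2\|(\nabla v^c)^0\|^2$ on $H_0^1$, \eqref{avg} also yields Korn's inequality (cf.~\cite{Brenner})
\begin{equation}\label{Korn}
\|\nabla_hv\|^2\lesssim\|(\nabla_hv)^0\|^2+h^{-1}\sum_F\|\jp v\|_{L^2(F)}^2,\qquad v\in\cV_{0,h}^3.
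\end{equation}

The unknowns at each time level are a piecewise constant $\rho_h>0$, a velocity $u_h\in\cV_{0,h}^3$, and $\vartheta_h\in\cV_h$ with positive face values $\vartheta_F$. We put $\theta_h=\hat\vartheta_h$ and $\theta_*|_K=\min_{F\subset\partial K}\vartheta_F$. The piecewise constants $m_h,p_h,S_h,H_h$ are evaluated at $(\rho_h,\hat u_h,\theta_h)$.

Let $u_{K,F}$ be the outward normal component of the mean of $u_h$ on $F\subset\partial K$. For piecewise constant $q$, the flux $J_h[q]\in\mathcal{RT}_h$ has zero normal trace on $\partial\Omega$, and on $F=K\cap L$
\[
J_h[q]\cdot n_K=q_Ku_{K,F}+\alpha_{K,F}(q_K-q_L),\qquad\alpha_{K,F}=1+\max(-u_{K,F},0).
\]
This is the upwind flux with added Lax--Friedrichs diffusion. With $D_t$ the backward difference quotient, set $\cL_hq=D_tq+\dv J_h[q]$. Vectors are treated componentwise.

For a function $B(\cdot|\cdot)$ of two states, define
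\[
R_h[B]|_K=\frac1\tau B(K^-|K)+\frac1{|K|}\sum_{F=K\cap L}|F|\alpha_{K,F}B(L|K),
\]
where $K^-$ stands for the state on $K$ at the previous time level. For a function $b$ of the density, $R_h[b]$ refers to $B_b=b(\rho')-b(\rho)-b'(\rho)(\rho'-\rho)$. Here primed variables belong to the first state. We also use the relative energy
\begin{equation}\label{BH}
B_H=H'-H-(\partial_\rho\Lambda-\tfrac12|\hat u|^2)(\rho'-\rho)-\hat u\cdot(m'-m)-\theta(S'-S).
\end{equation}
The method is to find $(\rho_h,u_h,\vartheta_h)$ such that, for all $v\in\cV_{0,h}^3$ and $w\in\cV_h$,
\begin{subequations}\label{scheme}
\begin{align}
\cL_h\rho_h&=0,\label{sa}\\
\ab{\cL_hm_h}v+\ab{\A(\theta_h)\nabla_hu_h-p_hI}{\nabla_hv}+\sum_K\frac{1+\theta_K}h\int_{\partial K}\jp{u_h}\cdot\jp v&=0,\label{sb}\\
\ab{\cL_hS_h-\varsigma_h}w+\ab{j_h}{\nabla_hw}&=0.\label{sc}
\end{align}
\end{subequations}
Here $j_h=\theta_*^{-1}\K(\theta_h)\nabla_h\vartheta_h$, and the entropy production $\varsigma_h$ is given on $K$ by
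\begin{equation}\label{prod}
\theta_h\varsigma_h=\A(\theta_h)\nabla_hu_h:\nabla_hu_h+j_h\cdot\nabla_h\vartheta_h+R_h[B_H]+\frac{1+\theta_K}{h|K|}\int_{\partial K}|\jp{u_h}|^2.
\end{equation}
The inertia is discretized through element means as in \cite{Karper}. Numerical dissipation is returned as heat as in \cite{HKL}. See \cite{GG} for another method based on the entropy equation, and \cite{CG} for nonlinear mobilities on general meshes.

The initial states are piecewise constant, with $\rho_h^0,\theta_h^0>0$ and
\[
(\rho_h^0,m_h^0,S_h^0,H_h^0)\to(\rho_0,m_0,S_0,H_0)\quad\text{in }L^1(\Omega).
\]
To obtain them, clip $\rho_0$ to $[N^{-3},N]$, $\theta_0$ to $[N^{-1},N]$ and $|u_0|$ to $[0,N]$, take element means, and let $N\to\infty$ slowly. A discrete quantity $q$ takes its $n$-th value on $((n-1)\tau,n\tau]$. Its piecewise linear interpolant in time is $\tilde q$.

Section \ref{sec2} proves stability and constructs the conforming fluxes. Section \ref{sec3} treats the temperature and the integrability of the pressure. Section \ref{sec4} estimates density oscillations, and Section \ref{sec5} proves convergence. We close with remarks in Section \ref{sec6}.

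\section{Stability and conforming fluxes}\label{sec2}

The goal of this section is to rewrite \eqref{scheme} as exact balance laws. We begin with Marini's identity, in the form used in \cite{Li}.

\begin{lemma}\label{Marini}
Let $\bm r_h|_K=(x-x_K)/3$. Let the field $\xi$ and the function $f$ be piecewise constant, with $\ab\xi{\nabla_hv}+\ab fv=0$ for all $v\in\cV_{0,h}$. Then $\xi+f\bm r_h\in\mathcal{RT}_h$, and its divergence is $f$. If the identity holds for all $v\in\cV_h$, the normal trace of $\xi+f\bm r_h$ vanishes on $\partial\Omega$.
\end{lemma}
\begin{proof}
On each element $\dv\bm r_h=1$ and $\bm r_h$ has mean zero. Hence
\[
\sum_K\int_{\partial K}(\xi+f\bm r_h)\cdot n_K\,v=\ab\xi{\nabla_hv}+\ab fv=0.
\]
The normal components are constant on faces. Taking for $v$ the basis function of a face shows that their jump there vanishes.
\end{proof}

Next we record two consequences of the definitions. On $K$,
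\[
\cL_hq=\frac{q_K-q_{K^-}}\tau+q_K\dv_hu_h+\frac1{|K|}\sum_{F=K\cap L}|F|\alpha_{K,F}(q_K-q_L).
\]
Thus, whenever $B=\Phi'-\Phi-W\cdot(U'-U)$ for functions $\Phi,W,U$ of the state,
\begin{equation}\label{chain}
W\cdot\cL_hU=\cL_h\Phi+(W\cdot U-\Phi)\dv_hu_h+R_h[B].
\end{equation}
For \eqref{BH} we have $U=(\rho,m,S)$ and $W\cdot U-H=p$. Moreover, by \eqref{eosp}--\eqref{Gibbs},
\begin{equation}\label{coerc}
\begin{aligned}
B_H&=\tfrac12\rho'|\hat u'-\hat u|^2+B_{\Lambda(\cdot,\theta)}+\int_\theta^{\theta'}(y-\theta)\partial_\theta S(\rho',y)\,dy\\
&\gtrsim\rho'|\hat u'-\hat u|^2+\theta B_{z\log z}+B_{z^\gamma}+|\theta'-\theta|^4.
\end{aligned}
\end{equation}
In particular, all terms in \eqref{prod} are nonnegative.

The second consequence concerns heat conduction. Let $w_h,w_h'\in\cV_h$ have face values $\log\vartheta_F$ and $\vartheta_F^{3/2}$. Let $\theta^*$ be the largest face value of $\vartheta_h$ on $K$. Then $\theta_*\le\theta_h\le\theta^*\le4\theta_h$ and $h|\nabla\vartheta_h|\approx\theta^*-\theta_*$. With $y=\theta^*/\theta_*$ this gives $h^2\varsigma_h\gtrsim(1+\theta_h^3)(y-1)^2/y$. Since $(y-1)^2/y\ge\max(\log^2y,\,y-2)$, we obtain
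\begin{equation}\label{heat}
\begin{gathered}
|\nabla_hw_h|^2+|\nabla_hw_h'|^2\lesssim\varsigma_h,\\
|j_h|\lesssim\big((1+\theta_h^3)\,y\,\varsigma_h\big)^{1/2}\lesssim\big((1+\theta_h^3)\varsigma_h\big)^{1/2}+h\varsigma_h.
\end{gathered}
\end{equation}
Also $|w_h-\log\theta_h|\lesssim h|\nabla_hw_h|$ and $|w_h'-\theta_h^{3/2}|\lesssim h|\nabla_hw_h'|$.

\begin{lemma}\label{exist}
The method \eqref{scheme} has a solution at every time level. Every solution conserves $\int_\Omega\rho_h$ and $\int_\Omega H_h$, and satisfies $\int_\Omega D_tS_h=\int_\Omega\varsigma_h$.
\end{lemma}
\begin{proof}
For given $u_h$, multiply \eqref{sa} by $|K|$. The resulting matrix has nonpositive off-diagonal entries and positive column sums. So \eqref{sa} determines $\rho_h>0$ continuously in $u_h$, and mass is conserved.

Let $X=(u_h,(\log\vartheta_F)_F)$, and let $\mathcal F(X)$ be the residual of \eqref{sb}--\eqref{sc}. By \eqref{chain} and \eqref{prod}, this residual tested with $(u_h,\vartheta_h)$ equals $\int_\Omega D_tH_h$. Tested with $(0,1)$ it equals $\int_\Omega(D_tS_h-\varsigma_h)$. This proves the identities for any solution.

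With $V(X)=(u_h,\vartheta_h-1)$ we have
\[
\mathcal F(X)\cdot V(X)=\int_\Omega D_t(H_h-S_h)+\int_\Omega\varsigma_h.
\]
Fix the mesh and the previous state, and suppose this is nonpositive. Since $H-S\ge H/2-C$ by \eqref{eosup}, both $H_h$ and $\varsigma_h$ are bounded. Then $u_h$ is bounded by \eqref{Korn}, and $\theta_h$ is bounded above. It is also bounded below, because $\varsigma_h\gtrsim|\theta_{K^-}-\theta_K|^4/(\tau\theta_K)$. By \eqref{heat}, $X$ is bounded.

Hence $\mathcal F\cdot V>0$ on a large sphere. Also $V(X)\cdot X>0$ for $X\ne0$, in face coordinates. So $\mathcal F$ has the Brouwer degree of the identity, and it has a zero.
\end{proof}

\begin{lemma}\label{bounds}
The following sequences are bounded in the indicated spaces:
\begin{gather*}
\rho_h\in L^\infty L^\gamma,\quad m_h\in L^\infty L^{5/4},\quad\theta_h\in L^\infty L^4\cap L^{17/3}(Q),\quad S_h\in L^2L^{5/4},\\
\varsigma_h\in L^1(Q),\quad\nabla_hu_h,\nabla_hw_h,\nabla_hw_h'\in L^2(Q),\quad u_h,\log\theta_h\in L^2L^6.
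\end{gather*}
Moreover, $\|R_h[b]\|_{L^1(Q)}\lesssim\sup_z|zb''(z)|$ for $b\in C^2(0,\infty)$.
\end{lemma}
\begin{proof}
Conservation of energy gives the bounds that are uniform in time. With \eqref{eosup} it bounds $\int_\Omega S_h$ from above, and hence $\int_Q\varsigma_h$. The gradient bounds follow from \eqref{Korn} and \eqref{heat}. The bound on $R_h[b]$ follows from \eqref{coerc}, since $R_h[z\log z]\lesssim\varsigma_h$. By \eqref{inv} and Sobolev's inequality, $u_h$ and $\theta_h^{3/2}$ are bounded in $L^2L^6$. Interpolation gives the $L^{17/3}$ bound.

As $\Psi$ is strictly decreasing, we may fix $Z_0$ with $\Psi(Z_0)\int_\Omega\rho_0<\int_\Omega S_0$. The total entropy increases, so \eqref{eosup} gives $\int_\Omega(\theta_h^{3/2}+\theta_h^3)\gtrsim1$ at all times, for small $h$. In view of the $L^4$ bound, $|\log\theta_h|\lesssim1$ on a set of measure $\gtrsim1$. Poincar\'e's inequality for $w_h^c$ and \eqref{inv} now bound $\log\theta_h$ in $L^2L^6$. The bound on $S_h$ follows from \eqref{eosS}.
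\end{proof}

To apply Lemma \ref{Marini}, we write the penalty as a stress. For $v\in\cV_{0,h}^3$ we have $\jp v=\jp{\nabla_hv}(x-x_F)$. So the last term of \eqref{sb} is $\ab{Y_h}{\nabla_hv}$, where the piecewise constant $Y_h$ is defined by
\[
\ab{Y_h}\Xi=\sum_K\frac{1+\theta_K}h\sum_{F\subset\partial K}\int_F\jp{u_h}\cdot\jp{\hat\Xi}(x-x_F).
\]
H\"older's and Poincar\'e's inequalities, with $\theta_h$ bounded in $L^4$, give
\begin{equation}\label{Y}
\|Y_h\|_{L^{4/3}}\lesssim\|\nabla_hu_h\|,\qquad|\ab{Y_h}\Xi|\lesssim h\|\nabla_hu_h\|\|\nabla\Xi\|_{L^4}\quad(\Xi\in W_0^{1,4}).
\end{equation}
Let $\sigma_h=\A(\theta_h)\nabla_hu_h+Y_h-p_hI$. The corrected fluxes are
\[
\sigma_h^\sharp=\sigma_h+(\cL_hm_h)\otimes\bm r_h,\qquad j_h^\sharp=j_h+(\cL_hS_h-\varsigma_h)\bm r_h.
\]
From now on $s\in(1,30/29)$ is an exponent that may be decreased when needed. We often use that an equi-integrable sequence tending to zero in measure tends to zero in $L^1$.

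\begin{theorem}\label{exact}
Let $b\in C^1[0,\infty)$ have at most linear growth, and $b_h=b(\rho_h)$. Then, in distributions on $Q$,
\begin{subequations}\label{laws}
\begin{align}
\partial_t\tilde b_h+\dv J_h[b_h]&=-(\rho_hb'(\rho_h)-b_h)\dv_hu_h-R_h[b],\label{la}\\
\partial_t\tilde m_h+\dv(J_h[m_h]-\sigma_h^\sharp)&=0,\label{lb}\\
\partial_t\tilde S_h+\dv(J_h[S_h]-j_h^\sharp)&=\varsigma_h.\label{lc}
\end{align}
\end{subequations}
The fluxes in \eqref{la} and \eqref{lc} have zero normal trace on $\partial\Omega$. For $q_h\in\{b_h,m_h,S_h\}$,
\begin{equation}\label{close}
\tilde q_h-q_h,\quad J_h[q_h]-q_h\otimes\hat u_h,\quad\sigma_h^\sharp-\sigma_h,\quad j_h^\sharp-j_h\ \longrightarrow\ 0\quad\text{in }L^1(Q).
\end{equation}
The differences that involve $m_h$ or $\sigma_h$ tend to zero in $L^s(Q)$.
\end{theorem}
\begin{proof}
Equation \eqref{la} is \eqref{chain}. The other two follow from Lemma \ref{Marini}, with the loads $\cL_hm_h$ and $\cL_hS_h-\varsigma_h$.

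Let a prime denote the state on $K^-$ or on a neighbor of $K$. Since $\alpha_{K,F}\ge1$, we have $B_H\lesssim(h+\tau)\theta_h\varsigma_h$, which tends to zero in measure. Outside sets of uniformly small measure, $\rho_h$, $\hat u_h$ and $\log\theta_h$ are bounded. By \eqref{coerc} it follows that $\rho_h'-\rho_h$, $\theta_h'-\theta_h$ and $\rho_h'(\hat u_h'-\hat u_h)$ tend to zero in measure. Hence
\begin{equation}\label{jumps}
q_h'-q_h\to0\quad\text{in measure}.
\end{equation}
An RT field on $K$ is bounded by its normal components. Those of $J_h[q_h]-q_h\otimes\hat u_h$ are
\[
q_K(u_{K,F}-\hat u_K\cdot n_K)+\alpha_{K,F}(q_K-q_L),
\]
without the second term on $\partial\Omega$. The first term is $O(h|q_K||\nabla u_h|)$. So the elementwise maximum of this difference tends to zero in measure. By an inverse estimate and $h\lesssim\tau$, so does $h\cL_hq_h$. Also $h\varsigma_h\to0$ in $L^1$.

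It remains to check equi-integrability. On $K$, the field $J_h[q_h]$ is bounded by the values of $|q_h|(1+|\hat u_h|+h|\nabla_hu_h|)$ on $K$ and its neighbors. For $b_h$ and $m_h$ this is bounded in $L^{30/29}(Q)$, because $\frac45+\frac16=\frac{29}{30}$. The same bound holds for $|S_h|(1+|\hat u_h|)$, by \eqref{eosS} and $\rho_h|\hat u_h||\log\theta_h|=|m_h||\log\theta_h|$. The remaining term $h|S_h||\nabla_hu_h|$ tends to zero in $L^1$ by \eqref{inv} with $r=5$. Finally, values at the previous time level obey the same bounds as $q_h$, except for $S_h^0$, which contributes $O(\tau)$ in $L^1(Q)$.
\end{proof}

\section{Temperature and pressure}\label{sec3}

In this section we pass to the limit in the convective terms and the temperature, and we exclude concentration of the pressure.

By Lemma \ref{bounds}, \eqref{inv} and \eqref{nc}, a subsequence satisfies $u_h\rightharpoonup u$ in $L^2L^6$ and $\nabla_hu_h\rightharpoonup\nabla u$ in $L^2(Q)$, with $u\in L^2H_0^1$. We may assume that $\rho_h\rightharpoonup\rho$, that $m_h$ converges weakly, and that $(\rho_h,\dv_hu_h,\log\theta_h)$ generates a Young measure $\nu_{t,x}$ \cite{Ball}. Thus every equi-integrable Carath\'eodory function of these variables converges weakly to its $\nu$-mean. We denote weak limits and $\nu$-means by a bar, and the first two variables of $\nu$ by $z$ and $d$. Variances and covariances refer to $\nu_{t,x}$.

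Let $\cB$ be the class of $b\in C^1[0,\infty)\cap C^2(0,\infty)$ that are constant for large $z$ and have $zb''$ bounded. Embed $\overline\Omega$ in a flat torus $\mathbb T$, and extend functions by zero to $\hat Q=(0,T)\times\mathbb T$. Let $\kappa_\epsilon$ be an even mollifier in $x$. A bounded sequence $y_h$ in a space $X$ is called \emph{equicontinuous} if
\[
\lim_{\epsilon\to0}\limsup_{h\to0}\|y_h-\kappa_\epsilon*y_h\|_X=0.
\]
The next lemma is a version of \cite[Lemma 5.1]{Lions}.

\begin{lemma}\label{product}
Let $q_h\in\{\rho_h,m_h,S_h,b_h\}$ with $b\in\cB$, and let $\eta\in C_c^\infty(Q)$. Then $\kappa_\epsilon*(\eta(q_h-\bar q))\to0$ in $L^r(\hat Q)$ for all $r<\infty$ and $\epsilon>0$. Consequently
\[
\int_Q\eta(q_h-\bar q)y_h\to0
\]
if $y_h$ is equicontinuous in $L^2L^5$. For $q_h=b_h$, equicontinuity in $L^s(\hat Q)$ suffices.
\end{lemma}
\begin{proof}
The fluxes and sources in \eqref{laws} are bounded in $L^1(Q)$. So $\kappa_\epsilon*(\eta q_h)$ has uniformly bounded variation in time with values in $C^1(\mathbb T)$, and it vanishes near $t=0$. It is therefore bounded in $L^\infty\cap BV$ and precompact in $L^r$. This proves the first claim. For the second, split $y_h=(y_h-\kappa_\epsilon*y_h)+\kappa_\epsilon*y_h$, and let $h\to0$ and then $\epsilon\to0$.
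\end{proof}

By \eqref{inv} and Rellich's theorem, $\hat u_h$ is equicontinuous in $L^2L^5$. With Theorem \ref{exact} we obtain
\begin{equation}\label{conv}
\bar m=\rho u,\qquad q_h\otimes\hat u_h\rightharpoonup\bar q\otimes u,\qquad J_h[q_h]\rightharpoonup\bar q\otimes u\quad\text{in }L^1(Q).
\end{equation}
The temperature can now be treated by the argument of \cite[Chapter 3]{FN}.

\begin{lemma}\label{temp}
There is $\theta>0$ such that $\theta_h\to\theta$ in $L^4(Q)$. Moreover, $\log\theta$ and $\theta^{3/2}$ belong to $L^2H^1$, and $\nabla_hw_h\rightharpoonup\nabla\log\theta$ in $L^2(Q)$.
\end{lemma}
\begin{proof}
Let $\chi$ be bounded and Lipschitz. Since $\log\theta_h-w_h^c\to0$ in $L^2(Q)$, the sequence $\chi(\log\theta_h)$ is equicontinuous in every $L^r$, $r<\infty$. Lemma \ref{product} with $q_h=b_h$ shows that density and temperature are independent under almost every $\nu_{t,x}$.

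With $q_h=S_h$ and $\chi=\arctan$, it shows that the entropy and $\chi$ are uncorrelated. By independence we may first average the entropy over $z$. The result is a strictly increasing function of the temperature, by \eqref{eosS}. Two strictly increasing functions are uncorrelated only under a Dirac mass. Thus $\log\theta_h$ converges in measure. The remaining claims follow from Lemma \ref{bounds} and \eqref{nc}.
\end{proof}

On $\mathbb T$, let $\Delta^{-1}$ annihilate constants and set $\cR_{jk}=\partial_j\partial_k\Delta^{-1}$. Summing over repeated indices, $(\PP\xi)_{ij}=\cR_{jk}\xi_{ik}$ is the projection onto gradients. Let $\cM$ denote any finite product of the $\cR_{jk}$, possibly the identity. It is self-adjoint and bounded on $L^r$ for $1<r<\infty$. For $\psi\in C_c^\infty(Q)$ with $0\le\psi\le1$, introduce the potential
\[
(\Phi_h)_{ij}=\cM\partial_j\Delta^{-1}(\psi\tilde m_{h,i}).
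\]
It is bounded in $L^\infty(0,T;W^{1,5/4}(\mathbb T))$. By \eqref{lb},
\begin{equation}\label{pot}
\begin{aligned}
\partial_t\Phi_h&=\cM\PP\big(\psi(\sigma_h^\sharp-J_h[m_h])\big)+\ell_h,\\
(\ell_h)_{ij}&=\cM\partial_j\Delta^{-1}\big(\tilde m_h\partial_t\psi+(J_h[m_h]-\sigma_h^\sharp)\nabla\psi\big)_i.
\end{aligned}
\end{equation}
The last bracket is bounded in $L^sL^1$, and $\partial_j\Delta^{-1}$ is convolution with an $L^s$ kernel. So $\ell_h$ is equicontinuous in $L^s(\hat Q)$.

The usual pressure estimate tests \eqref{la} with $\tr\Phi_h$. We cannot do that, because $R_h[b]$ is bounded only in $L^1$ and $\Phi_h$ need not be uniformly bounded. We therefore treat small and large values of the potential separately.

\begin{lemma}\label{pressure}
The sequence $p_h$ is bounded in $L^s_{\rm loc}(Q)$ for some $s>1$, and it is equi-integrable on $Q$.
\end{lemma}
\begin{proof}
Take $\cM=\mathrm{id}$ and $\phi_h=\tr\Phi_h$. Since $\tr\PP(fI)$ is $f$ minus its spatial mean, \eqref{pot} gives
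\[
\partial_t\phi_h+\psi p_h=\Gamma_h,\qquad\Gamma_h\text{ bounded in }L^s(\hat Q).
\]
Let $\chi_N$ be the truncation to $[-N,N]$, with $N\ge1$. The function $\phi_h-\chi_N(\phi_h)$ has compact support in time, so its time derivative has integral zero. With $s'=s/(s-1)$ this yields
\begin{equation}\label{large}
\int_{\{|\phi_h|>N\}}\psi p_h=\int_{\{|\phi_h|>N\}}\Gamma_h\lesssim N^{-1/s'}.
\end{equation}
Next let $b(z)=(1+z)^\epsilon$. For small $\epsilon>0$, $\tilde b_h$ is bounded in $L^{s'}(Q)$, $J_h[b_h]$ in $L^2L^5$, and the right side of \eqref{la} in $L^1(Q)$. Testing \eqref{la} with $\chi_N(\phi_h)$ gives
\begin{equation}\label{small}
\int_{\{|\phi_h|\le N\}}\tilde b_h\psi p_h\lesssim N+\int_Q\big(\tilde b_h|\Gamma_h|+|J_h[b_h]||\nabla\phi_h|\big)\lesssim N.
\end{equation}
We have $\tilde b_h\ge\{t/\tau\}b_h$ almost everywhere, where $\{\cdot\}$ is the fractional part. Taking $N=k^{\epsilon/2}$ in \eqref{large} and \eqref{small}, we find
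\[
\int_{\{\rho_h>k\}}\{t/\tau\}\psi\rho_h^\gamma\lesssim k^{-\epsilon/(2s')}.
\]
On each time step $\rho_h$ is constant in time and $\{t/\tau\}$ has mean $\frac12$. Choose $\psi=1$ near a given compact set and sum over dyadic $k$. This bounds $\rho_h^\gamma$ in $L^s_{\rm loc}(Q)$ for a smaller $s>1$. The first claim follows, as $p_h\lesssim1+\rho_h^\gamma+\theta_h^4$.

To reach the boundary, let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$ and $\epsilon s'<1$. On a Lipschitz domain every mean zero function in $L^{s'}$ is the divergence of a field in $W_0^{1,s'}$ \cite[Section III.3]{Galdi}. Choose such a field $v$ whose divergence is $\delta^{-\epsilon}$ minus its mean. Testing \eqref{lb} with $v$ and integrating over $(0,T)$ gives $\int_Qp_h\delta^{-\epsilon}\lesssim1$. Together with the local bound and the bound in $L^\infty L^1$, this proves equi-integrability.
\end{proof}

\section{Oscillations of the density}\label{sec4}

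We now derive the substitute for the effective viscous flux identity. It is an elliptic system in a Hilbert space of density oscillations. The construction is related to the H-measures of Tartar and G\'erard \cite{Tartar,Gerard}.

Fix a free ultrafilter on our subsequence. In this section all limits are taken along it. Bounded real sequences then converge, bounded sequences in $L^s$ converge weakly, and limits that already exist are unchanged.

Consider sequences $f=(f_h)$ that are bounded in every $L^r(\hat Q)$, $r<\infty$, with the seminorms $\lim\|f_h\|_{L^r}$. Let $\cH_0$ be the closure, for these seminorms, of the span of
\begin{equation}\label{gen}
\cM\big(\eta(b_h-\bar b)\big),\qquad\eta\in C_c^\infty(Q),\quad b\in\cB.
\end{equation}
Let $\cH$ be the Hilbert space obtained from $\cH_0$ and $\ab f{f'}_\cH=\lim\int_{\hat Q}f_hf_h'$ by factoring out null elements and completing.

\begin{lemma}\label{module}
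The operators $\cR_{jk}$ and multiplication by any $\omega\in L^\infty(\hat Q)$ preserve $\cH_0$. For $f\in\cH_0$, the commutator $[\omega,\cR_{jk}]f_h$ tends to zero in every $L^r$, $r<\infty$. If $\beta(t,x,z)$ is a bounded Carath\'eodory function on $Q\times[0,\infty)$, then $\beta(\cdot,\rho_h)-\bar\beta\in\cH_0$.
\end{lemma}
\begin{proof}
For $\omega\in C^\infty(\mathbb T)$, the commutator $[\omega,\cM]$ has order $-1$. It is thus compact on $L^r(\mathbb T)$ for $1<r<\infty$, and its composition with $1-\kappa_\epsilon*$ tends to zero in the $L^2$ operator norm. By Lemma \ref{product}, $[\omega,\cM](\eta(b_h-\bar b))\to0$ in $L^2$, and by interpolation in every $L^r$. Sums of products of smooth functions of $t$ and of $x$ are dense in each $L^r(\hat Q)$. So the same holds for every $\omega\in L^\infty$, by H\"older's inequality. This proves the first two claims for the generators \eqref{gen}, and then for $\cH_0$ by continuity.

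For the last claim, replace $z$ by $\min(z,N)$. This changes $\beta(\cdot,\rho_h)$ only on a set of measure $O(1/N)$. Then approximate in $L^r(Q;C[0,N])$ by finite sums $\sum\eta_ib_i$ with $b_i\in\cB$ constant on $[N,\infty)$.
\end{proof}

Thus multiplications and the $\cR_{jk}$ are commuting self-adjoint operators on $\cH$. For $f,f'\in\cH_0$, let $(f|f')$ be the weak limit of $f_hf_h'$. This extends to a continuous, positive semidefinite bilinear map $\cH\times\cH\to L^1(\hat Q)$, with $\int\omega(f|f')=\ab{\omega f}{f'}_\cH$. Put $|f|=(f|f)^{1/2}$. Taking indicator functions for $\omega$, we see that almost everywhere
\[
(\cR_{jk}f|f')=(f|\cR_{jk}f'),\qquad|\cR_{jk}f|\le|f|,\qquad|(f|f')|\le|f||f'|.
\]

A sequence $X_h$ bounded in some $L^s$, $s>1$, has \emph{class} $[X_h]\in\cH$ if
\[
\lim\int_{\hat Q}X_hf_h=\ab{[X_h]}f_\cH\qquad\text{for all }f\in\cH_0.
\]
Every sequence bounded in $L^2$ has a class, by the Riesz theorem. Taking classes commutes with multiplications and with $\cR_{jk}$. We call $X_h$ \emph{negligible} if its class is zero, which need only be checked on \eqref{gen}. By Lemma \ref{module} and duality, $[\omega,\cR_{jk}]X_h$ is negligible for every $X_h$ bounded in $L^s$.

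\begin{lemma}\label{negl}
Sequences that are equicontinuous in $L^s$ are negligible. So are $Y_h$ and $\nabla_hu_h-\nabla u_h^c$.
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{product}, since $\cM$ preserves equicontinuity. Let $X_h$ be one of the other two sequences. By \eqref{nc} and \eqref{Y}, $X_h\rightharpoonup0$ in $L^{4/3}(Q)$ and
\[
\Big|\int_Q\psi X_h\cM(\eta b_h^c)\Big|\lesssim h+h\|\nabla b_h^c\|_{L^4(Q)}.
\]
The functions $b_h-b_h^c$ and $h\nabla b_h^c$ are uniformly bounded. By \eqref{avg} and \eqref{jumps} they tend to zero in $L^2$, hence in $L^4$. So $\psi X_h$ is negligible. Now let $\psi$ increase to $1$ on $Q$.
\end{proof}

\begin{theorem}\label{flux}
The sequence $\PP(\psi\sigma_h)$ is negligible.
\end{theorem}
\begin{proof}
It is bounded in $L^s$ by Lemma \ref{pressure}. Let $W_h=\partial_t\Phi_h+u_h^c\cdot\nabla\Phi_h$. By Theorem \ref{exact} and \eqref{inv}, $J_h[m_h]-\tilde m_h\otimes u_h^c\to0$ in $L^s$. Hence \eqref{pot} gives
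\begin{equation}\label{W}
W_h=\cM\PP(\psi\sigma_h)+C_h+\ell_h+o(1)\quad\text{in }L^s(\hat Q),
\end{equation}
where $(C_h)_{ij}=[u_{h,k}^c,\cM\cR_{jk}](\psi\tilde m_{h,i})$.

Write $\frac1s=\frac45+\frac1r$, so that $r<6$. The unit ball of $H^1(\mathbb T)$ is covered by finitely many arbitrarily small $L^r$ balls with smooth centers. Commutators with smooth functions are compact. Therefore the set of all $[v,\cM\cR_{jk}]f$ with $\|v\|_{H^1}\le1$ and $\|f\|_{L^{5/4}}\le1$ is precompact in $L^s(\mathbb T)$. It follows that $C_h$ is equicontinuous in $L^s(\hat Q)$. By \eqref{W} and Lemma \ref{negl}, it suffices to prove
\begin{equation}\label{goal}
\lim\int_Q\eta(b_h-\bar b)W_h=0\qquad(\eta\in C_c^\infty(Q),\ b\in\cB).
\end{equation}

Consider one component of $\Phi_h$. It is bounded in $W^{1,s}(\hat Q)$, so it converges in measure to its weak limit $\Phi$. The field $U_h=(\tilde b_h,J_h[b_h])$ is bounded in $L^\infty(Q)\times L^2L^6$. Its space-time divergence is bounded in $L^1$ by \eqref{la}. Testing this divergence with $\eta\chi_\epsilon(\Phi_h-\Phi)$ gives
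\[
\Big|\int_{\{|\Phi_h-\Phi|\le\epsilon\}}\eta\,U_h\cdot\nabla_{t,x}(\Phi_h-\Phi)\Big|\lesssim\epsilon.
\]
The integrand is bounded in $L^s$, and the measure of the complementary set tends to zero. So the integral over $Q$ tends to zero. By \eqref{close} and \eqref{conv},
\[
\lim\int_Q\eta b_hW_h=\lim\int_Q\eta\,U_h\cdot\nabla_{t,x}\Phi_h=\int_Q\eta\bar b\,(\partial_t\Phi+u\cdot\nabla\Phi).
\]
In the first equality, the integrands differ by a sequence that is bounded in $L^s$ and tends to zero in measure. The choice $b=1$ identifies the last bracket as the weak limit of $W_h$, and \eqref{goal} follows.
\end{proof}

Truncating at a small level to absorb an $L^1$ source is a device of Boccardo and Murat \cite{BM}, see also \cite{CDM}. The commutator argument follows \cite{Lions}. We can now extract pointwise information on $\nu$. In the next theorem $p$ means the function $z\mapsto p(z,\theta(t,x))$.

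\begin{theorem}\label{osc}
There is $g\in L^2(Q)$ such that, almost everywhere in $Q$,
\begin{subequations}
\begin{align}
\Var(p)&\lesssim(1+\theta)^2g^2,\label{oa}\\
\Cov(z^\gamma,d)&\ge-C\theta^{3/2}\big(\overline{z^\gamma}-\rho^\gamma\big),\label{ob}\\
\Cov(b,d)&\ge-Cg^2\quad\text{for bounded }b\in C^1\text{ with }0\le b'\le2z^{2/3}.\label{oc}
\end{align}
\end{subequations}
The constant $C$ is independent of $b$. Moreover, $\Var(z)\in L^1(Q)$.
\end{theorem}
\begin{proof}
Let $G=[\nabla_hu_h]$ and $g=|G|$. By Lemma \ref{negl}, $G=[\nabla u_h^c]=\PP G$. Since $\cR_{jk}\cR_{il}=\cR_{ik}\cR_{jl}$, we have $(G|G^T)=|\tr G|^2$, and hence $|G^0|^2\ge\frac12g^2$.

For a bounded Carath\'eodory function $\beta$, the class $f=[\beta(\cdot,\rho_h)]$ satisfies $|f|^2=\Var(\beta)$ and $(f|\tr G)=\Cov(\beta,d)$. Thus
\begin{equation}\label{CS}
|\Cov(\beta,d)|\lesssim g\Var(\beta)^{1/2}.
\end{equation}
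As $d\in L^2(\nu_{t,x})$ almost everywhere, truncation extends \eqref{CS} to $\beta\in L^2(\nu_{t,x})$.

Set $\omega=\psi/(1+\theta)$. By Theorem \ref{flux}, $\PP(\omega\sigma_h)$ is negligible. By Lemmas \ref{temp}, \ref{pressure} and \ref{negl}, we may drop $Y_h$ from $\sigma_h$ and replace $\theta_h$ by $\theta$. Spatial means are negligible too. Taking the trace, we see that $\omega p(\rho_h,\theta)$ has a class $\pi$, and that
\begin{equation}\label{Lame}
\PP(\pi I)=\PP(\omega\A(\theta)G),\qquad\pi=\tr\PP(\omega\A(\theta)G).
\end{equation}

Let $\beta_k=\min(\omega p,k)$, with class $f_k$. We use the formula
\begin{equation}\label{pairs}
\Cov(\beta,\beta')=\tfrac12\iint(\beta(y)-\beta(z))(\beta'(y)-\beta'(z))\,d\nu(y)\,d\nu(z)
\end{equation}
for two functions $\beta,\beta'$ of the density. It gives $|f_k|^2\le\Cov(\omega p,\beta_k)=(\pi|f_k)$, and so $|f_k|\le|\pi|\lesssim\psi g$. Letting $k\to\infty$ proves \eqref{oa} where $\psi>0$. Since $\psi$ is arbitrary, this and the estimates below hold on all of $Q$.

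By dominated convergence in \eqref{pairs}, $f_k$ is a Cauchy sequence in $\cH$. Its limit is $\pi$, because $\beta_k(\cdot,\rho_h)\to\omega p(\rho_h,\theta)$ uniformly in $h$ in some $L^s$. Hence $(\pi|\tr G)=\omega\Cov(p,d)$. Pairing the first equation of \eqref{Lame} with $G=\PP G$ yields
\begin{equation}\label{positive}
\Cov(p,d)\gtrsim(1+\theta)g^2.
\end{equation}

Write $p=p_\infty z^\gamma+\beta$, where $|\partial_z\beta|\lesssim\theta$ by \eqref{eosp}. From \eqref{positive}, \eqref{CS}, Young's inequality and \eqref{oa},
\[
(1+\theta)\Cov(z^\gamma,d)\ge c\Var(p)-C\Var(\beta).
\]
Now $|p(y)-p(z)|\gtrsim(y+z)^{2/3}|y-z|$. By \eqref{pairs}, the right side is at least
\[
\iint\big(c(y+z)^{4/3}-C\theta^2\big)|y-z|^2\,d\nu\,d\nu\ge-C\theta^{5/2}\iint\frac{|y-z|^2}{(y+z)^{1/3}}\,d\nu\,d\nu,
\]
since the first integrand is negative only if $y+z\lesssim\theta^{3/2}$. The last integrand is bounded by a multiple of $\frac12(y^\gamma+z^\gamma)-(\frac{y+z}2)^\gamma$. By Jensen's inequality its integral is $\lesssim\overline{z^\gamma}-\rho^\gamma$. This proves \eqref{ob}.

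For \eqref{oc}, insert \eqref{visc} in the second equation of \eqref{Lame}:
\[
\pi=\omega(\tfrac43\mu+\lambda)\tr G+\tr\PP(\omega\mathbb BG^{\rm s}).
\]
Since $0\le b'\lesssim\partial_zp$, we have $\Cov(b,p)\gtrsim\Var(b)$. Pairing with $[b_h]$ gives
\[
(\tfrac43\mu+\lambda)\Cov(b,d)\ge c\Var(b)-C(1+\theta)^{1/2}g\Var(b)^{1/2}\ge-C(1+\theta)g^2,
\]
which is \eqref{oc}.

Finally, $|y-z|^\gamma\lesssim|p(y)-p(z)|$ implies
\[
\Var(z)\lesssim\Var(p)^{3/5}\lesssim((1+\theta)g)^{6/5}.
\]
This is integrable because $(1+\theta)g\in L^{4/3}(Q)$.
\end{proof}

Estimate \eqref{oa} is a pointwise relative of Feireisl's bound on the oscillation defect measure \cite{F01}. For the Stokes system with pressure $\rho^\gamma$, the energy equation gives the left side of \eqref{ob} a sign \cite{BB}. Here the thermal pressure leaves an error term, which the next section removes.

\section{Strong convergence}\label{sec5}

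Following the idea of \cite{BB}, we measure oscillations through the defect of $z^\gamma$. Precisely, we compare $\rho$ with $\rho_\gamma=(\overline{z^\gamma})^{1/\gamma}\ge\rho$.

Extend $\rho$ and $u$ by zero outside $\Omega$. For $t<0$, set $u=0$ and let $\nu$ be concentrated at $z=\rho_0$, $d=0$. Differential relations are understood in distributions on $D=(-1,T)\times\mathbb R^3$, which encodes the initial and boundary conditions. We write $\cL\zeta=\partial_t\zeta+\dv(\zeta u)$.

We need the following form of renormalization. Let $\zeta\in L^\infty(D)$, $f\in L^1(D)$, and let $\mathfrak m\ge0$ be a finite measure. If $B\in C^1$ is nondecreasing and Lipschitz, then $\cL\zeta\le f+\mathfrak m$ implies
\begin{equation}\label{ren}
\cL B(\zeta)+(\zeta B'(\zeta)-B(\zeta))\dv u\le B'(\zeta)f+\|B'\|_{L^\infty}\mathfrak m.
\end{equation}
To see this, mollify in $t$ and $x$, multiply by $B'$ of the mollified function, and remove the mollification in $t$. Then remove it in $x$ by the commutator lemma \cite[Lemma II.1]{DL}, which states that $\dv((\kappa_\epsilon*\zeta)u)-\kappa_\epsilon*\dv(\zeta u)\to0$ in $L^1_{\rm loc}$.

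Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, equals $z$ on $[0,1]$, and is constant on $[3,\infty)$. The function $t_k=zT_k'-T_k$ satisfies
\begin{equation}\label{tk}
|t_k|\le T_k1_{\{z>k\}},\qquad|t_k'|\lesssim1_{\{z>k\}}.
\end{equation}

\begin{lemma}\label{transport}
Part 1 of Definition \ref{weak} holds. Moreover, $\rho_\gamma-\rho\in L^2(Q)$ and
\begin{equation}\label{sub}
\cL T_k(\rho_\gamma)+t_k(\rho_\gamma)\dv u\le C\theta^{3/2}(\rho_\gamma-\rho).
\end{equation}
\end{lemma}
\begin{proof}
Minkowski's inequality and $\gamma<2$ give $\rho_\gamma-\rho\le\Var(z)^{1/2}\in L^2(Q)$. The equation $\cL\rho=0$ follows from \eqref{la} and \eqref{conv}. In the same way, for $b\in\cB$ with $b(0)=0$,
\begin{equation}\label{limb}
\cL\bar b+\overline{(zb'-b)}\dv u+\Cov(zb'-b,d)=-\lim R_h[b].
\end{equation}
Let $\mathfrak m_l=-\lim R_h[T_l]\ge0$, where $l$ runs through the powers of $3$. Since $\sum_lz|T_l''|$ is bounded, Lemma \ref{bounds} shows that the masses of the $\mathfrak m_l$ are summable. By \eqref{CS}, \eqref{tk} and dominated convergence, $\Cov(t_l,d)\to0$ in $L^1$. Hence
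\[
e_l:=\mathfrak m_l(D)+\|\Cov(t_l,d)\|_{L^1}+\big\|\overline{z1_{\{z>l\}}}\big\|_{L^1}\to0.
\]

Let $B\in C^1$ be nondecreasing and constant for large arguments. If $-\lim R_h[b]\le\mathfrak m$, then \eqref{ren} and \eqref{limb} give
\begin{equation}\label{renb}
\cL B(\bar b)+\big(B'(\bar b)\,\overline{zb'}-B(\bar b)\big)\dv u\le-B'(\bar b)\Cov(zb'-b,d)+\|B'\|_{L^\infty}\mathfrak m.
\end{equation}
First take $b=T_l$. Both $\bar b$ and $\overline{zb'}$ tend to $\rho$ almost everywhere, and $0\le\overline{zb'}\le\bar b$. So the coefficient of $\dv u$ is uniformly bounded. In the limit we obtain the renormalized equation with $\le$. Applying \eqref{ren} to $-\bar b$ gives the opposite inequality. General $B$ are differences of nondecreasing ones, so Part 1 follows.

Next define convex functions $F_k$ by $F_k(0)=F_k'(0)=0$ and $F_k''=T_k'\,(z^\gamma)''$. They increase to $z^\gamma$ and have a constant slope $c_k$ on $[3k,\infty)$. Since $T_k'$ is nonincreasing, $zF_k'\le\gamma F_k$. The functions $q_k=zF_k'-F_k$ are bounded, increase to $(\gamma-1)z^\gamma$, and satisfy $0\le q_k'\le2z^{2/3}$. Choose $l=l(k)\ge3k$ with $c_ke_l\le2^{-k}$, and put
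\[
b_k=F_k\circ T_l=F_k-c_k(z-T_l)\in\cB.
\]
Then
\[
zb_k'-b_k=q_k+c_kt_l,\qquad-\lim R_h[b_k]\le c_k\mathfrak m_l,\qquad0\le zb_k'\le\gamma b_k.
\]
With $M=\overline{z^\gamma}$, we also have $\bar b_k\to M$ and $\overline{zb_k'}\to\gamma M$ almost everywhere.

By \eqref{oa}, $z^\gamma\in L^2(\nu_{t,x})$, so $\Cov(q_k,d)\to(\gamma-1)\Cov(z^\gamma,d)$ almost everywhere. By \eqref{oc}, these covariances have an integrable lower bound. Fatou's lemma therefore applies in \eqref{renb}, and with \eqref{ob} we get
\[
\cL B(M)+(\gamma MB'(M)-B(M))\dv u\le CB'(M)\theta^{3/2}(M-\rho^\gamma).
\]
Take $B(M)=T_k((M+\epsilon)^{1/\gamma})$. Then $B'(M)(M-\rho^\gamma)\le\rho_\gamma-\rho$. Letting $\epsilon\to0$ gives \eqref{sub}.
\end{proof}

The coefficient $\theta^{3/2}$ in \eqref{sub} is unbounded, so Gronwall's lemma does not apply directly. We use instead that $\rho\theta^{3/2}\in L^1(Q)$, which holds because $\frac35+\frac38<1$.

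\begin{lemma}\label{density}
The densities $\rho_h$ converge to $\rho$ in measure.
\end{lemma}
\begin{proof}
Let $y=\rho_\gamma-\rho$ and $y_k=T_k(\rho_\gamma)-T_k(\rho)\in[0,y]$. By Lemma \ref{transport} and \eqref{tk},
\[
\cL T_k(\rho)=-t_k(\rho)\dv u,\qquad\cL y_k\le f_k:=Cy\big(1_{\{\rho_\gamma>k\}}|\dv u|+\theta^{3/2}\big),
\]
and $f_k\in L^1$. Apply \eqref{ren} to $\zeta=y_k/\epsilon-T_k(\rho)$, with $C^1$ approximations of $\min(\zeta,0)$ whose derivatives tend to $1_{\{\zeta<0\}}$. Adding the equation for $T_k(\rho)$ gives
\[
\cL\min\big(T_k(\rho),y_k/\epsilon\big)\le\epsilon^{-1}1_{\{\zeta<0\}}f_k-1_{\{\zeta\ge0\}}t_k(\rho)\dv u.
\]
On $\{\zeta\ge0\}$, \eqref{tk} gives $|t_k(\rho)|\le\epsilon^{-1}y1_{\{\rho>k\}}$. We integrate, recalling that $y=0$ for $t<0$, and let $k\to\infty$. The terms with $\dv u$ disappear because $y\in L^2(Q)$. For almost every $t$ there remains
\[
\int_\Omega\min(\rho,y/\epsilon)(t)\lesssim\int_Q\theta^{3/2}\,\frac y\epsilon\,1_{\{y<\epsilon\rho\}}\le\int_Q\rho\theta^{3/2}1_{\{0<y<\epsilon\rho\}}.
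\]
The right side tends to zero with $\epsilon$. Hence $\rho=0$ wherever $y>0$. But $\rho=0$ forces $z=0$ $\nu$-almost surely, and then $y=0$. So $\overline{z^\gamma}=\rho^\gamma$ almost everywhere. By strict convexity, the law of $z$ is a Dirac mass.
\end{proof}

We arrive at the main result.

\begin{theorem}\label{main}
Under the assumptions of Section \ref{sec1}, the method \eqref{scheme} is solvable. Every sequence of its solutions with $h\lesssim\tau\to0$ has a subsequence such that
\begin{gather*}
\rho_h\to\rho\ \text{ in }L^{5/3}(Q),\qquad\theta_h\to\theta\ \text{ in }L^4(Q),\\
u_h\rightharpoonup u\ \text{ in }L^2L^6,\qquad\nabla_hu_h\rightharpoonup\nabla u\ \text{ in }L^2(Q),
\end{gather*}
where $(\rho,u,\theta)$ is a weak solution in the sense of Definition \ref{weak}. In particular, \eqref{NSF} with the anisotropic coefficients \eqref{visc} has a weak solution for every $T>0$.
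\end{theorem}
\begin{proof}
Solvability is Lemma \ref{exist}. By Lemmas \ref{temp}, \ref{pressure} and \ref{density}, the stated convergences hold, and $p_h$, $E(\rho_h,\theta_h)$ and $S_h$ converge in $L^1(Q)$ to their values at $(\rho,\theta)$. Part 1 of the definition is Lemma \ref{transport}. Part 2 follows from \eqref{lb}, \eqref{close}, \eqref{conv} and $Y_h\rightharpoonup0$. By \eqref{conv}, $m_h\cdot\hat u_h\rightharpoonup\rho|u|^2$ in $L^1(Q)$, so conservation of the discrete energy gives Part 4.

For Part 3, consider an element on which $h|\nabla w_h|\le1$. Taylor expansion of the face values gives
\[
|\theta_*^{-1}\nabla\vartheta_h-\nabla w_h|\lesssim h|\nabla w_h|^2,\qquad|\theta_h/\theta_*-1|\lesssim h|\nabla w_h|.
\]
So $j_h-\K(\theta)\nabla_hw_h\to0$ in measure. By \eqref{heat}, $j_h$ is equi-integrable. Identifying its weak limit on each set $\{\theta\le N\}$, we find $j_h\rightharpoonup\K(\theta)\nabla\log\theta$ in $L^1(Q)$.

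Likewise, $\xi_h=(\theta_h\theta_*)^{-1/2}\nabla_h\vartheta_h$ is bounded in $L^2(Q)$ and converges weakly to $\nabla\log\theta$. By \eqref{prod},
\[
\varsigma_h\ge\theta_h^{-1}\A(\theta_h)\nabla_hu_h:\nabla_hu_h+\K(\theta_h)\xi_h\cdot\xi_h.
\]
These quadratic forms are nonnegative. By Egorov's theorem, along a subsequence their coefficients converge uniformly and boundedly outside sets of arbitrarily small measure. Their integrals against nonnegative test functions are therefore weakly lower semicontinuous. Passing to the limit in \eqref{lc} with \eqref{close} and \eqref{conv} proves Part 3.
\end{proof}

\section{Concluding remarks}\label{sec6}

Marini's correction turns a nonconforming method for the NSF system into exact balance laws. From them we obtained unconditional convergence of the method, and existence of weak solutions with large anisotropic viscosity. The theorem gives no rate, and it concerns subsequences because uniqueness of weak solutions is not available.

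Two restrictions remain. As in \cite{FN}, we need $a>0$ and $p_\infty>0$, so the pure ideal gas law $p=\rho\theta$ is not covered. In addition, the anisotropic part $\mathbb B$ may grow only like $\theta^{1/2}$, while $\mu$ grows like $\theta$. The exponent $1/2$ is used only in \eqref{oc}, and we do not know whether it can be raised to $1$.

\begin{thebibliography}{99}
\bibitem{Ball} Ball, J.M.: A version of the fundamental theorem for Young measures. In: PDEs and Continuum Models of Phase Transitions, Lecture Notes in Phys. 344, 207--215. Springer (1989)
\bibitem{BM} Boccardo, L., Murat, F.: Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations. Nonlinear Anal. \textbf{19}, 581--597 (1992)
\bibitem{Brenner} Brenner, S.C.: Korn's inequalities for piecewise $H^1$ vector fields. Math. Comp. \textbf{73}, 1067--1087 (2004)
\bibitem{BB} Bresch, D., Burtea, C.: Global existence of weak solutions for the anisotropic compressible Stokes system. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{37}, 1271--1297 (2020)
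\bibitem{BJ} Bresch, D., Jabin, P.-E.: Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor. Ann. of Math. \textbf{188}, 577--684 (2018)
\bibitem{CG} Canc\`es, C., Guichard, C.: Numerical analysis of a robust free energy diminishing finite volume scheme for parabolic equations with gradient structure. Found. Comput. Math. \textbf{17}, 1525--1584 (2017)
\bibitem{CDM} Conti, S., Dolzmann, G., M\"uller, S.: The div-curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$. C. R. Math. \textbf{349}, 175--178 (2011)
\bibitem{CR} Crouzeix, M., Raviart, P.-A.: Conforming and nonconforming finite element methods for solving the stationary Stokes equations I. RAIRO \textbf{7}(R-3), 33--75 (1973)
\bibitem{DL} DiPerna, R.J., Lions, P.-L.: Ordinary differential equations, transport theory and Sobolev spaces. Invent. Math. \textbf{98}, 511--547 (1989)
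\bibitem{F01} Feireisl, E.: On compactness of solutions to the compressible isentropic Navier--Stokes equations when the density is not square integrable. Comment. Math. Univ. Carolin. \textbf{42}, 83--98 (2001)
\bibitem{FKN} Feireisl, E., Karper, T., Novotn\'y, A.: A convergent numerical method for the Navier--Stokes--Fourier system. IMA J. Numer. Anal. \textbf{36}, 1477--1535 (2016)
\bibitem{FL} Feireisl, E., Luk\'a\v cov\'a-Medvi\v dov\'a, M.: Convergence of a mixed finite element--finite volume scheme for the isentropic Navier--Stokes system via dissipative measure-valued solutions. Found. Comput. Math. \textbf{18}, 703--730 (2018)
\bibitem{FLMS} Feireisl, E., Luk\'a\v cov\'a-Medvi\v dov\'a, M., Mizerov\'a, H., She, B.: On the convergence of a finite volume method for the Navier--Stokes--Fourier system. arXiv:1903.08526 (2019)
\bibitem{FLSY} Feireisl, E., Luk\'a\v cov\'a-Medvi\v dov\'a, M., She, B., Yuan, Y.: Convergence of a finite volume method to weak solutions for the compressible Navier--Stokes--Fourier system. arXiv:2603.20758 (2026)
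\bibitem{FN} Feireisl, E., Novotn\'y, A.: Singular Limits in Thermodynamics of Viscous Fluids, 2nd edn. Birkh\"auser (2017)
\bibitem{Galdi} Galdi, G.P.: An Introduction to the Mathematical Theory of the Navier--Stokes Equations, 2nd edn. Springer (2011)
\bibitem{GG} Gawlik, E.S., Gay-Balmaz, F.: Variational and thermodynamically consistent finite element discretization for heat conducting viscous fluids. Math. Models Methods Appl. Sci. \textbf{34}, 243--284 (2024)
\bibitem{Gerard} G\'erard, P.: Microlocal defect measures. Comm. Partial Differential Equations \textbf{16}, 1761--1794 (1991)
\bibitem{HKL} Herbin, R., Kheriji, W., Latch\'e, J.-C.: On some implicit and semi-implicit staggered schemes for the shallow water and Euler equations. ESAIM Math. Model. Numer. Anal. \textbf{48}, 1807--1857 (2014)
\bibitem{KP} Karakashian, O.A., Pascal, F.: A posteriori error estimates for a discontinuous Galerkin approximation of second-order elliptic problems. SIAM J. Numer. Anal. \textbf{41}, 2374--2399 (2003)
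\bibitem{Karper} Karper, T.K.: A convergent FEM-DG method for the compressible Navier--Stokes equations. Numer. Math. \textbf{125}, 441--510 (2013)
\bibitem{Li} Li, Y.: Superconvergent flux recovery of the Rannacher--Turek nonconforming element. arXiv:1910.10828 (2019)
\bibitem{Lions} Lions, P.-L.: Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models. Oxford University Press (1998)
\bibitem{Marini} Marini, L.D.: An inexpensive method for the evaluation of the solution of the lowest order Raviart--Thomas mixed method. SIAM J. Numer. Anal. \textbf{22}, 493--496 (1985)
\bibitem{PS} Perrin, C., Saleh, K.: A convergent FV-FEM scheme for the stationary compressible Navier--Stokes equations. arXiv:1907.03610 (2019)
\bibitem{Tartar} Tartar, L.: H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations. Proc. Roy. Soc. Edinburgh Sect. A \textbf{115}, 193--230 (1990)
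\end{thebibliography}
\end{document}
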